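\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\eps{\varepsilon}
\newcommand\del{\partial}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\Kc{\mathcal K}
\newcommand\Sc{\mathcal S}
\newcommand\Tc{\mathcal T}
\newcommand\Lc{\mathcal L}
\newcommand\Fc{\mathcal F}
\newcommand\Nc{\mathcal N}
\newcommand\Gc{\mathcal G}
\newcommand\Ec{\mathcal E}
\newcommand\app{\mathrm{app}}
\newcommand\nn{\mathfrak n}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bf\Large Global-in-time validity of the Nambu--Goto law for domain walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
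\maketitle

\begin{abstract}
We prove that thin domain walls of the equation $-\Box\phi+\eps^{-2}W'(\phi)=0$ in $\RR^{1+3}$ follow timelike minimal hypersurfaces for all time. For every global timelike minimal graph which is flat outside a light cone and asymptotically planar, we construct solutions that differ from a kink centred on it by $O(\eps t^{-1/2})$, and we show that this persists under small perturbations of the data. As a special case, the planar wall of every nondegenerate double-well potential is asymptotically stable in three space dimensions, with no condition on internal modes or resonances. The proof treats the wall as a wave-Klein-Gordon system whose mass operator varies with the wave component.
\end{abstract}

\section{Introduction}

\paragraph{Model problem.}
Domain walls are the simplest topological defects of relativistic field theory. Walls of thickness $\eps$ are described by\footnote{Points are written $(t,y,x)\in\RR\times\RR^2\times\RR$, and $p=(t,y)$. We set $\Box_0=-\del_t^2+\Delta_y$ and $\Box=\Box_0+\del_x^2$. Gradients, divergences and products such as $\nabla h\cdot\nabla h$ on $\RR^{1+2}$ refer to the metric $\mathrm{diag}(-1,1,1)$. The product in $L^2_x=L^2(\RR;\RR^m)$ is $\la\cdot,\cdot\ra$.}
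\begin{equation}\label{eq:model}
-\Box\phi+\eps^{-2}W'(\phi)=0,\qquad \phi:\RR^{1+3}\to\RR^m,
\end{equation}
where $W:\RR^m\to\RR$ is smooth. Let $Q$ be a kink, that is, a nonconstant solution of $Q''=W'(Q)$ with limits $a_\pm$ at $\pm\infty$. We assume throughout that
\begin{equation}\label{eq:H}
W''(a_\pm)>0,\qquad H:=-\del_z^2+W''(Q)\ge0,\qquad \ker H=\RR Q',
\end{equation}
and we translate $Q$ so that $\int z|Q'|^2dz=0$. For a monotone scalar kink the last two conditions are automatic, because $Q'$ has no zero. Thus \eqref{eq:H} covers every scalar potential with two adjacent nondegenerate vacua, including the $\phi^4$, $\phi^6$ and sine-Gordon models.

The Nambu--Goto law \cite{VS,Neu} predicts that a thin wall sweeps out a timelike minimal hypersurface, also called a membrane. For a graph $\Gamma=\{x=h(t,y)\}$ this means
\begin{equation}\label{eq:membrane}
\mathcal H[h]:=-\dv\frac{\nabla h}{\sqrt{1+\nabla h\cdot\nabla h}}=0,\qquad 1+\nabla h\cdot\nabla h>0,
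\end{equation}
and the prediction is
\[
\phi\approx Q(d/\eps),\qquad d:=\frac{x-h}{\sqrt{1+\nabla h\cdot\nabla h}} .
\]

We wish to justify this for infinite time. The displacement $u$ of the wall from its predicted position is a massless field on $\RR^{1+2}$, and the deformation $v$ of its profile is a Klein-Gordon field with an operator-valued mass. The bound states of $H$ give components of $v$ with linear decay rate $t^{-1}$. The quadratic terms are therefore not integrable in time, and they may be resonant. Moreover $u$ decays only like $t^{-1/2}$, and it acts on $v$ without derivatives, through the potential $\eps^{-2}W''(Q((x-u)/\eps))$.

\paragraph{Previous work and motivation.}
Bellettini, Novaga and Orlandi \cite{BNO} obtained the Nambu--Goto law as a limit of \eqref{eq:model} under a priori assumptions on the solutions. Jerrard \cite{Jerrard} proved it for well-prepared data, and El Smaily and Jerrard \cite{ESJ} refined the description of the interface. The closest result to ours is that of del Pino, Jerrard and Musso \cite{dPJM}, who constructed solutions with a precise pointwise expansion around a given membrane. These theorems concern a bounded time interval which is fixed as $\eps\to0$. On the other hand, Brendle \cite{Brendle} and Lindblad \cite{Lindblad} showed that nearly flat membranes exist globally; the dimension considered here is covered by \cite{Lindblad}. To our knowledge it has remained open whether the field follows these membranes for all time. The known global examples are special solutions, such as static ones or the travelling waves of \cite{VV}.

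Even for the flat membrane $h=0$, the only published asymptotic stability theorem in $\RR^{1+3}$ that we know of is due to Cuccagna \cite{Cuccagna}. It treats the $\phi^4$ model. Its proof, which also uses modulation and hyperboloids along the wall, depends on the particular threshold resonance of that model. In one space dimension, asymptotic stability theorems for kinks require symmetry or further conditions on the potential; see for instance \cite{KMM,KMMV,CLY}.

\paragraph{Main result.}
Our starting point is the work of Dong and Wyatt \cite{DW} on a wave-Klein-Gordon system with undifferentiated wave component. They absorb the term $uv$ into a varying mass, so that only $\del u$ appears in the energy estimate and in the estimate along rays. Following Katayama \cite{Katayama}, they also exploit a total derivative in the wave source to bound $u$ itself.

Both ideas have a counterpart for walls. The varying mass is the Schr\"odinger operator centred at $x=u$, and the total derivative comes from the conservation of momentum normal to the wall. Along rays we put the whole nonlinear potential into the energy. This gives the sharp decay of $v$ without normal forms and without dispersion in $x$, which is why \eqref{eq:H} is the only spectral assumption.

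Let $\HH=\{t^2-|y|^2=1,\ t>0\}$ be the hyperbolic plane. Let $Y$ denote any of the Lorentz generators of $\RR^{1+2}$ or the scaling field $t\del_t+y\cdot\del_y$. We call $h$ \emph{admissible} if it is a smooth solution of \eqref{eq:membrane} for all $t\ge2$, its data at $t=2$ are supported in $|y|\le1$, and
\begin{equation}\label{eq:planar}
\liminf_{s\to\infty}\ \frac1s\sum_{|I|\le9}\|(Y^Ih)(s\,\cdot)\|_{L^2(\HH)}=0 .
\end{equation}
Condition \eqref{eq:planar} says that some sequence of blow-downs of $\Gamma$ tends to the plane. No smallness of the data is assumed. All smooth data supported in the unit disc and small in $H^{12}\times H^{11}$ give admissible solutions (Lemma~\ref{lem:membrane}).

\begin{theorem}[Global validity of the Nambu--Goto law]\label{thm:main}
Assume \eqref{eq:H} and let $h$ be admissible. There exist $K,C,\eps_0>0$, and smooth data $(\phi_0^\eps,\phi_1^\eps)$ for $0<\eps\le\eps_0$, with the following property. Let $\varphi_0,\varphi_1\in C_c^\infty(\RR^3;\RR^m)$ be supported in $|y|\le1$ and satisfy
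\[
\|\varphi_0\|_{H^{14}}+\|\varphi_1\|_{H^{14}}\le\eps^K .
\]
Then the solution of \eqref{eq:model} with $(\phi,\del_t\phi)|_{t=2}=(\phi_0^\eps+\varphi_0,\phi_1^\eps+\varphi_1)$ exists for all $t\ge2$, and
\begin{equation}\label{eq:main}
\sup_{y,x}\big|\phi-Q(d/\eps)\big|\le C\eps\,t^{-1/2}\qquad\text{for all }t\ge2 .
\end{equation}
\end{theorem}

For a monotone scalar kink it follows that the level set $\{\phi=Q(0)\}$ lies within distance $O(\eps^2t^{-1/2})$ of $\Gamma$ at every time.

\paragraph{Stability of planar walls.}
The case $h=0$ extends the asymptotic stability theorem of \cite{Cuccagna} to all potentials and systems satisfying \eqref{eq:H}.

\begin{theorem}[Asymptotic stability of planar walls]\label{thm:flat}
Assume \eqref{eq:H} and let $\eps=1$. For every $R>0$ there exist $\delta_0,C>0$ such that the following holds. If $\varphi_0,\varphi_1\in C_c^\infty(\RR^3;\RR^m)$ are supported in $|y|\le R$ and $\delta:=\|\varphi_0\|_{H^{14}}+\|\varphi_1\|_{H^{14}}\le\delta_0$, then the solution with data $(Q(x)+\varphi_0,\varphi_1)$ at $t=0$ exists for all $t\ge0$, and
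\[
|\phi(t,y,x)-Q(x)|\le C\delta(1+t)^{-1/2}.
\]
\end{theorem}

This is the decay rate of free waves along the wall. For the $\phi^4$ model, the theorem stated in \cite{Cuccagna} has additional decay away from $|y|=t$, which we do not pursue.

\subsection*{Outline}
Section~\ref{sec:basics} introduces the foliation and an estimate for waves with a source in divergence form. Section~\ref{sec:approx} constructs a global approximate wall, and Section~\ref{sec:tools} gives the linear estimates around it. The bootstrap argument is set up in Section~\ref{sec:boot}. Its bounds are improved in Sections~\ref{sec:energy}--\ref{sec:KG}, and the theorems are proved in Section~\ref{sec:proof}. We use without comment the standard local theory and finite speed of propagation for wave equations \cite{Hormander}.

\section{Basics of the hyperboloidal foliation}\label{sec:basics}

\subsection{Vector fields and commutators}

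All perturbations will be supported over $\Kc:=\{p:|y|\le1+|t-2|\}$. For $t>|y|$ write $p=s\omega$ with $\omega\in\HH$, and set $\tau=\log s$ and $\omega^0=t/s=\cosh\rho$. In $\Kc\cap\{s\ge3\}$ we have $\rho\le\tau$ and $s\le t\le s^2$. With $\Delta$ the Laplacian of $\HH$,
\begin{equation}\label{eq:box}
-\Box_0=\del_s^2+2s^{-1}\del_s-s^{-2}\Delta .
\end{equation}
Indices range as follows: $a,b\in\{1,2\}$, $\alpha,\beta\in\{0,1,2\}$ and $i,j\in\{0,1,2,3\}$. The Killing fields of $\HH$ are $L_a=t\del_a+y^a\del_t$ and $L_3=y^1\del_2-y^2\del_1$. We use the two families
\[
Y\in\{s\del_s,L_1,L_2,L_3\},\qquad Z\in\{\del_s,L_1,L_2,L_3\}.
\]
Orthonormal frames of $\HH$ and of Minkowski space are given by
\[
e_a=\frac1{\omega^0}\Big(L_a+\frac{\omega^a\omega^b}{1+\omega^0}L_b\Big),
\qquad D_0=\del_s,\quad D_a=s^{-1}e_a,\quad D_3=\del_x .
\]
Unless stated otherwise, tensor components refer to the frame $D_i$, and $D\psi$ denotes all the $D_i\psi$.

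By a \emph{combination} we mean a linear combination whose coefficients are bounded together with all their $Y$-derivatives. Each $D_\alpha$ is a combination of the $Z$, and each $sD_\alpha$ is a combination of the $Y$. A computation gives $[L_l,e_1]=\beta_le_2$ and $[L_l,e_2]=-\beta_le_1$, where
\[
(\beta_1,\beta_2,\beta_3)=\Big(\frac{\omega^2}{1+\omega^0},-\frac{\omega^1}{1+\omega^0},-1\Big).
\]
Hence $[Z,D_a]$ is a combination of $D_1,D_2$, while $[Z,D_0]=[Z,D_3]=0$. Also $s\nabla_{D_\alpha}D_\beta$ is a combination of $D_0,D_1,D_2$. The $L_l$ commute with $\Box_0$, so \eqref{eq:box} gives
\begin{equation}\label{eq:comm}
|[Z^I,\Box_0]\psi|\lesssim s^{-2}\sum_{|J|\le|I|,\,\alpha}|D_\alpha Z^J\psi| .
\end{equation}
Finally, $\del_t=s^{-2}(ts\del_s-y^aL_a)$ and $\del_a=t^{-1}(L_a-y^a\del_t)$. Thus each Cartesian derivative in $p$ is $t/s^2$ times a combination of the $Y$.

\subsection{Sobolev and product inequalities}

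Let $\psi$ be supported in $\Kc$ and take values in a Hilbert space. If $\psi$ depends on $x$, this space is $L^2_x$ unless we say otherwise. Set
\[
\|\psi\|=s\|\psi(s\,\cdot)\|_{L^2(\HH)},\qquad
[\psi]_n=\sum_{|I|\le n}\|L^I\psi\|,\qquad
\|\psi\|_n=\sum_{|I|\le n}\Big(\int_{s-1}^s\|Z^I\psi\|^2ds'\Big)^{1/2}.
\]
These are functions of $s$. We write $|\psi|_\infty$ for the supremum of the Hilbert norm $|\psi|$ on $[s-1,s]\times\HH$.

\begin{lemma}\label{lem:sob}
For $s\ge4$ we have
\begin{gather}
|\psi|\lesssim(st)^{-1/2}[\psi]_2,\qquad
s|\psi|_\infty+\sup_{[s-1,s]}\|\psi\|\lesssim\|\psi\|_2,\label{eq:sob}\\
\|\psi\|_3\lesssim\|\psi\|_0^{5/8}\|\psi\|_8^{3/8}.\label{eq:interp}
\end{gather}
If $|I_1|+\dots+|I_l|\le n\le8$, then
\begin{equation}\label{eq:tame}
\big\||Z^{I_1}\psi|\cdots|Z^{I_l}\psi|\big\|_0\lesssim|\psi|_\infty^{l-1}\|\psi\|_n .
\end{equation}
If $n\in\{7,8\}$, $|I_1|+\dots+|I_l|\le8$, and none of the $|I_\nu|$ exceeds $n$, then
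\begin{equation}\label{eq:prod}
\big\||Z^{I_1}\psi_1|\cdots|Z^{I_l}\psi_l|\big\|_0\lesssim s^{1-l}\|\psi_1\|_n\cdots\|\psi_l\|_n .
\end{equation}
\end{lemma}

\begin{proof}
In polar coordinates $(\rho,\vartheta)$ the measure is $\sinh\rho\,d\rho\,d\vartheta$, and $\del_\vartheta=L_3$, $\del_\rho=\cos\vartheta L_1+\sin\vartheta L_2$. Sobolev's inequality on $[\rho,\rho+1]\times\mathbb S^1$, or on a disc when $\rho\le1$, gives the first bound in \eqref{eq:sob}. The second follows from Sobolev's inequality on unit cylinders in $[s-1,s]\times\HH$, and in $s$ alone. It implies \eqref{eq:prod}, since all factors but one have order at most $4$.

For the rest, extend $\psi$ in $s$ by higher order reflection and cut it off. The fields $Z$ are divergence free for $ds\,d\omega$. As in \cite{Hamilton}, integration by parts gives
\[
\|Z\psi\|_{L^{p_1}}^2\lesssim\|\psi\|_{L^{p_0}}\|Z^2\psi\|_{L^{p_2}},\qquad 2/p_1=1/p_0+1/p_2\le1 .
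\]
Iteration yields \eqref{eq:interp}. It also bounds $\|Z^I\psi\|_{L^{2\nu/|I|}}$, for $|I|\le\nu$, by the power $1-|I|/\nu$ of $\|\psi\|_{L^\infty}$ times the power $|I|/\nu$ of $\max_{|J|=\nu}\|Z^J\psi\|_{L^2}$. H\"older's inequality with $\nu=|I_1|+\dots+|I_l|$ gives \eqref{eq:tame}.
\end{proof}

\subsection{Waves with a source in divergence form}

The function $\zeta=(\rho/\sinh\rho)^{1/2}$ satisfies $-\Delta\zeta=\frac14(1+\rho^{-2}-\sinh^{-2}\rho)\zeta$. This gives the known Hardy--Poincar\'e identity (see \cite{BGG})
\[
\int_\HH|\nabla_\HH\psi|^2-\tfrac14\psi^2=\int_\HH|\nabla_\HH\psi-\psi\nabla_\HH\log\zeta|^2+\tfrac14(\rho^{-2}-\sinh^{-2}\rho)\psi^2 .
\]
Set $B=(-\Delta-\frac14)^{1/2}$. Since $\nabla_\HH\log\zeta$ is bounded, we obtain
\begin{equation}\label{eq:hardy}
\|\psi\|_{L^2(\HH)}\le2\|\nabla_\HH\psi\|_{L^2(\HH)},\qquad
\|\psi\|_{H^1(\rho\le\tau)}\lesssim\tau\|B\psi\|_{L^2(\HH)}\quad(\tau\ge1).
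\end{equation}
The next lemma plays the role of the splitting in \cite{Katayama,DW}. Its proof uses the reduction to a wave equation on $\HH$, as in \cite{Tataru}.

\begin{lemma}\label{lem:wave}
Let $u,J,F$ be smooth and supported in $\Kc$, with $\Box_0u=\dv J+F$ for $s\ge s_0\ge3$. For $n\ge1$,
\begin{align*}
[u]_n+s[\del_su]_{n-1}\lesssim{}&s[J]_n+s^{1/2}[(u,\del_su,J)]_n(s_0)\\
&+s^{1/2}\int_{s_0}^s\min\Big\{\log\lambda,\,1+\log\frac s\lambda\Big\}\big([J]_n+\lambda[F]_n\big)(\lambda)\,\frac{d\lambda}{\lambda^{1/2}} .
\end{align*}
\end{lemma}

\begin{proof}
Put $\tilde u=s^{1/2}u$, $\tilde J=s^{3/2}J$ and $\pi=\del_\tau\tilde u+\tilde J^0$. The equation becomes
\[
\del_\tau\tilde u=\pi-\tilde J^0,\qquad \del_\tau\pi=-B^2\tilde u-G,\qquad
G=\tfrac12\tilde J^0+\dv_\HH(\tilde J^ae_a)+s^{5/2}F .
\]
In Duhamel's formula, the sources at time $\tau'$ contribute
\[
-\cos((\tau-\tau')B)\tilde J^0-B^{-1}\sin((\tau-\tau')B)G
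\]
to $\tilde u(\tau)$. We estimate the second term by duality. If $\psi$ is the image of a unit vector of $L^2(\HH)$ under $B^{-1}\sin((\tau-\tau')B)$, then $\|B\psi\|_{L^2}\le1$ and $\|\psi\|_{L^2}\le\tau-\tau'$. The sources are supported in $\rho\le\tau'$, so \eqref{eq:hardy} gives
\[
\Big|\int_\HH G\psi\Big|\lesssim\min\{\tau',1+\tau-\tau'\}\,\|(\tilde J,s^{5/2}F)(\tau')\|_{L^2(\HH)} .
\]
The initial value of $\pi$ is treated in the same way. Commuting with $L^I$ proves the bound on $[u]_n$.

The contribution of the sources to $\pi(\tau)$ is bounded in $L^2$ by $\|B\tilde J^0\|_{L^2}+\|G\|_{L^2}$, which costs one more field $L$. Since $s\del_su=s^{-1/2}(\pi-\tilde J^0-\frac12\tilde u)$, the bound on $s[\del_su]_{n-1}$ follows.
\end{proof}

\section{The membrane and the approximate wall}\label{sec:approx}

\subsection{Decay of the membrane}

By local existence, $h$ extends to slightly earlier times, with support in $\Kc$. All functions below are defined on this extended time interval. Let $\Sc^\lambda$ be the class of smooth functions $f(p)$ supported in $\Kc$ such that
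\[
\|(Y^If)(s\,\cdot)\|_{L^2(\HH)}\le C_Is^{-\lambda}\qquad\text{for all $I$ and all $s\ge3$.}
\]
By \eqref{eq:sob}, $\Sc^\lambda\Sc^{\lambda'}\subset\Sc^{\lambda+\lambda'}$, and $|Y^If|\lesssim t^{-1/2}$ for $f\in\Sc^{1/2}$. Apply Lemma~\ref{lem:wave} with $J=0$ to the functions $(s\del_s)^nf$. For smooth $f$ supported in $\Kc$ this gives
\begin{equation}\label{eq:S3}
\Box_0f\in\Sc^3\quad\Longrightarrow\quad f\in\Sc^{1/2}.
\end{equation}
Let $\mathcal J$ be the linearisation of $\mathcal H$ at $h$.

\begin{lemma}\label{lem:membrane}
If $h$ is admissible, then $h\in\Sc^{1/2}$ and $\Box_0h\in\Sc^3$. If moreover $F\in\Sc^3$, the solution of $\mathcal Jf=F$ with zero data at $t=2$ satisfies $f\in\Sc^{1/2}$ and $\Box_0f\in\Sc^3$. Smooth data supported in the unit disc and sufficiently small in $H^{12}\times H^{11}$ give an admissible $h$.
\end{lemma}

\begin{proof}
With $\tilde h=s^{1/2}h$ and $\bar\del=(\del_\tau,e_1,e_2)$, equation \eqref{eq:membrane} reads
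\begin{equation}\label{eq:htilde}
(\del_\tau^2-\Delta-\tfrac14)\tilde h=s^{-3}\sum_{|I|\le2}c_I\,\bar\del^I\tilde h .
\end{equation}
Each $c_I$ is a combination of quadratic monomials in $(\tilde h,\bar\del\tilde h)$, divided by $1+\nabla h\cdot\nabla h$. The fields $Y$ commute with the operator on the left.

Let $\mathbf e_n^2$ be $\sum_{|I|\le n}\|\bar\del Y^I\tilde h\|_{L^2(\HH)}^2$ with the usual correction for the second order terms on the right, and put $\mathbf y_n=s^{-3/2}\mathbf e_n$. By \eqref{eq:hardy}, the term $\frac14\tilde h$ contributes a growth rate of at most $\frac14$ to $\mathbf e_n$. In each commutator term all factors but one have the form $Y^J\tilde h$ or $\bar\del Y^J\tilde h$ with $|J|\le(n+1)/2$. As long as $\mathbf y_8$ is small and $\mathbf y_{n'}$ is bounded, we therefore have
\[
\del_\tau\mathbf e_n\le(\tfrac14+C_n\mathbf y_{n'}^2)\,\mathbf e_n,\qquad n\ge8,\quad n'=\lfloor n/2\rfloor+3<n .
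\]
By \eqref{eq:planar}, $\mathbf y_8$ is as small as we wish at some time. It then stays small and is $O(s^{-1})$. Gronwall's inequality and induction give $\mathbf e_n\lesssim s^{1/4}$ for all $n$. So the right side of \eqref{eq:htilde}, which equals $-s^{5/2}\Box_0h$, is $O(s^{-9/4})$ in $L^2(\HH)$ with all its $Y$-derivatives. Hence $\Box_0h\in\Sc^3$, and \eqref{eq:S3} applies.

The function $s^{1/2}f$ solves a linear equation of the form \eqref{eq:htilde}, with coefficients $c_I$ bounded with all $Y$-derivatives and with a source of size $s^{-1/2}$. The same energy estimate, started at a large $s$, bounds all its energies by $Cs^{1/4}$. Thus $\Box_0f\in\Sc^3$, and \eqref{eq:S3} applies again.

For small data, local theory up to $t=5$ shows that $\mathbf y_8$ is small at $s=3$. The estimate above then continues the solution for all time, as in \cite{Lindblad}, and gives \eqref{eq:planar}.
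\end{proof}

\subsection{Expansion in the thickness}

From now on $h$ is a fixed admissible solution. We write
\[
q(x)=Q(x/\eps),\qquad V=\eps^{-2}W''(q),\qquad H_\eps=-\del_x^2+V,\qquad \ell(x)=\eps+\min(|x|,1).
\]
We expand to an order $M$, and $\eps$ is always small in terms of all other parameters. Constants in $\lesssim$ do not depend on $\eps$. The notation $a\preceq b$ means $a\le\eps^{-C}b$, where \emph{the exponent $C$ depends only on $W,Q,h$}. In particular it does not depend on $M$, or on the exponents $K$ and $K_1$ chosen later.

For a timelike graph $x=f(p)$, introduce the unit normal and the normal coordinates
\[
\nu=\frac{(-\nabla f,1)}{\sqrt{1+\nabla f\cdot\nabla f}},\qquad \Theta(p,x)=(p,f(p))+x\nu(p).
\]
Let $\gamma$ be the induced metric and $\mathsf S=d\nu$ the shape operator, so that $\tr\mathsf S=\mathcal H[f]$. In these coordinates the Minkowski metric is $dx^2+\gamma_x$, with $\gamma_x=\gamma((1+x\mathsf S)\,\cdot,(1+x\mathsf S)\,\cdot)$. The wave operator is
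\begin{equation}\label{eq:fermi}
\del_x^2+\kappa\del_x+\Box_{\gamma_x},\qquad
\kappa=\mathcal H[f]-x\tr\big(\mathsf S^2(1+x\mathsf S)^{-1}\big).
\end{equation}
If $f\in\Sc^{1/2}$, the components of $\mathsf S$ obey the bounds of $\Sc^{5/2}$. Also $\mathcal H[f]+\Box_0f\in\Sc^3$, since this expression is at least cubic in the derivatives of $f$.

As in \cite{Neu,dPJM}, we look for
\begin{equation}\label{eq:ansatz}
f=h+\sum_{n=2}^M\eps^nf_n(p),\qquad A=Q(z)+\sum_{n=2}^{M+1}\eps^nA_n(p,z),\qquad z=x/\eps .
\end{equation}
Call a function of $(p,z)$ \emph{elementary} if it is a finite sum of products of a function in $\Sc^3$ and a Schwartz function of $z$.

\begin{lemma}\label{lem:formal}
There are elementary $A_n$, and $f_n\in\Sc^{1/2}$ with $\Box_0f_n\in\Sc^3$, such that the Taylor series in $\eps$, at fixed $(p,z)$, of
\[
\mathcal R=-\del_z^2A+W'(A)-\eps\kappa(p,\eps z)\del_zA-\eps^2\Box_{\gamma_{\eps z}}A
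\]
vanishes up to and including order $M+1$.
\end{lemma}

\begin{proof}
By \eqref{eq:H}, $Q'$ decays exponentially, and $H$ is invertible on Schwartz functions orthogonal to $Q'$. The terms of order $0$ and $1$ vanish because $Q''=W'(Q)$ and $\mathcal H[h]=0$. Order $2$ reads $HA_2=-\tr(\mathsf S^2)|_{f=h}\,zQ'$, which is solvable by the normalisation of $Q$. Order $n\ge3$ reads
\[
HA_n=(\mathcal Jf_{n-1})Q'+G_n,
\]
where $G_n$ depends only on $f_2,\dots,f_{n-2}$ and $A_2,\dots,A_{n-1}$. Every term of $G_n$ contains one of the $A_l$, two factors $\mathsf S$, or a nonlinear term of $\mathcal H$. So $G_n$ is elementary. Lemma~\ref{lem:membrane} provides $f_{n-1}$ with $\mathcal Jf_{n-1}=-\la G_n,Q'\ra/\la Q',Q'\ra$, and we then solve for $A_n$.
\end{proof}

\subsection{Adapted coordinates}

We write $c=O_*(s^{-\lambda})$ if all derivatives $Y^I(s\del_x)^nc$ are $O(s^{-\lambda})$, uniformly in $\eps$.

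\begin{proposition}[The approximate wall]\label{prop:app}
There are $\theta>0$ and $T_0\ge3$, depending only on $h$, a smooth function $\phi_\app$, and a diffeomorphism $\Psi$ of $\{t\ge T_0\}$ onto a set containing $\{t\ge T_0+1\}$, with the following properties. The map $\Psi$ moves points by at most $1/10$. For $p\notin\Kc$ we have $\Psi=\mathrm{id}$ and $\phi_\app=q$. For $s\ge T_0+3$ we have $\phi_\app\circ\Psi=A$, and (i) and (ii) hold.
\begin{enumerate}
\item[(i)] Let $g$ be the pullback of the Minkowski metric $\eta$ by $\Psi$, and $k^{ij}=g^{ij}-\eta^{ij}$. With $\nabla_i$ the flat connection,
\begin{equation}\label{eq:T}
\Tc:=-\Box_g=-\nabla_i(g^{ij}\nabla_j)+b^jD_j=-\Box_0-\del_x^2-k^{ij}D_iD_j+c^jD_j,
\end{equation}
where $k^{ij}=O_*(s^{-3/2})$, $k^{33}=O_*(s^{-3})$ and $b^j,c^j=O_*(s^{-5/2})$. For $|x|\le\theta s$,
\begin{equation}\label{eq:block}
k^{3j}=0,\qquad |Y^Ic^3|\lesssim\ell s^{-3}.
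\end{equation}
\item[(ii)] With $r=\Tc A+\eps^{-2}W'(A)$,
\begin{equation}\label{eq:res}
|Y^I(\eps^{-2}W''(A)-V)|\lesssim s^{-3}\ \text{ pointwise},\qquad
\|Y^I\del_x^nr\|\lesssim\eps^{M-n}s^{-2}.
\end{equation}
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(iii)] On each bounded time interval, $\phi_\app=A\circ\Theta^{-1}$ in a fixed neighbourhood of $\Gamma$. The error $r_\app=-\Box\phi_\app+\eps^{-2}W'(\phi_\app)$ is $O(\eps^{M-n})$ in the spacetime norm $H^n$ over that interval.
\item[(iv)] $|\phi_\app-Q(d/\eps)|\lesssim\eps t^{-1/2}$ pointwise for $t\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. With $f$ as in \eqref{eq:ansatz}, set
\[
\Psi=\mathrm{id}+\Xi,\qquad \Xi=f\,\del_x+x\,\chi\big(x/(\theta s)\big)(\nu-\del_x),
\]
and $\Xi=0$ for $p\notin\Kc$. Recall that $|Y^If|\lesssim t^{-1/2}$ and that a Cartesian derivative in $p$ costs $t/s^2\le1$. Since $s(t/s^2)^2t^{-1/2}\le1$ and $s(t/s^2)t^{-1/2}\le1$, the Cartesian $C^1$ norm of $\Xi$ is $O(T_0^{-1/2}+\theta)$. We make it less than $1/10$. Then $\Psi$ is a diffeomorphism with the stated image, by the contraction principle. The choice does not depend on $M$, because $f-h=O(\eps^2)$ in $\Sc^{1/2}$.

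The frame components of $\nabla\Xi$ are $O_*(s^{-3/2})$, which gives the bounds on $k,b,c$. The component $k^{33}$ is at least quadratic in the derivatives of $f$, because $\del_x\Xi^3$ is. For $|x|\le\theta s$ we have $\Psi=\Theta$, so $k^{3j}=0$ and $c^3=-\kappa$. As $\mathcal H[f]=O(\eps^2)$ in $\Sc^3$, \eqref{eq:fermi} gives \eqref{eq:block}.

The first bound in \eqref{eq:res} is clear from \eqref{eq:ansatz}. For $|x|\le\theta s$ we have $r=\eps^{-2}\mathcal R$. Each derivative of $\mathcal R$ in $\eps$, $Y$ and $z$ is a sum of terms with one elementary factor, the other factors being bounded by powers of $1+|z|$. Taylor's formula gives the bound on $r$ in this region. For $|x|\ge\theta s$, every term of $r$ contains a rapidly decreasing function evaluated at $|z|\ge\theta s/\eps$, and the bound follows again.

For $t\le T_0+2$, the map $\Theta$ parametrises a tubular neighbourhood of fixed width, since the graph is flat outside a compact set. Use a cutoff in the normal coordinate to join $A\circ\Theta^{-1}$ near the graph to $Q((x-f)/\eps)$ away from it. On $T_0+1\le t\le T_0+2$, use a cutoff in $t$ to join the result to $A\circ\Psi^{-1}$. In both steps the two functions agree for $p\notin\Kc$, and they differ by $O(\eps^\infty)$ in every Sobolev norm where the cutoff varies. This defines $\phi_\app$, and Taylor's formula gives (iii).

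For (iv), define $d_f$ like $d$ with $f$ in place of $h$. Then $|d-d_f|\lesssim\eps^2(1+|d_f|)t^{-1/2}$. The function $d_f$ vanishes on the graph of $f$ and has normal derivative $1$ there. All Cartesian derivatives of $f$ are $O(t^{-1/2})$, so
\[
|d_f\circ\Psi-x|\lesssim t^{-1/2}\min(|x|,x^2),
\]
and the left side is at most $|x|/2$ if $T_0$ is large. Now use the exponential decay of $Q'$ and $|A-q|\lesssim\eps^2s^{-3}$. For $t\le T_0+2$ the same argument applies near $\Gamma$, and away from $\Gamma$ both functions are $a_\pm+O(\eps^\infty)$.
\end{proof}

We fix $s_0\ge T_0+3$, depending only on $W,Q,h$, so large that for $s\ge s_0$ the tensor $k$ is small compared with the constants in \eqref{eq:coer1}--\eqref{eq:coer3} below. We put $T=(s_0+1)^2+1$.

\section{Tools for energy estimates}\label{sec:tools}

\subsection{Energy estimate with a varying mass operator}

For a function $\psi(x)$, let $\psi^\perp$ be its component orthogonal to $q'$. Zero is an isolated eigenvalue of $H$, so rescaling gives, with norms in $L^2_x$,
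\begin{equation}\label{eq:coer1}
|\psi^\perp_x|+\eps^{-1}|\psi^\perp|\lesssim|H_\eps^{1/2}\psi|,\qquad |\psi_{xx}^\perp|\lesssim|H_\eps\psi| .
\end{equation}
We have $|\ell q''|\lesssim|q'|$, and $q'$ decays exponentially on the scale $\eps$. Hence
\begin{equation}\label{eq:coer2}
|\ell\psi_x|\lesssim|H_\eps^{1/2}\psi|+|\psi|,\qquad
|\mathbf 1_{|x|\ge\theta s/2}\,\del_x^n\psi|\lesssim|H_\eps^{n/2}\psi|+s^{-1}|\psi|\quad(n=1,2).
\end{equation}

Given $u(p)$, set
\[
(\sigma_u\psi)(p,x)=\psi(p,x-u(p)),\qquad \Tc_u=\sigma_u^{-1}\Tc\sigma_u,\qquad
D^u_i=\sigma_u^{-1}D_i\sigma_u=D_i-(D_iu)\del_x .
\]
We define the energy
\[
E_u(\psi)=\|(D_0^u+s^{-1})\psi\|^2+\sum_a\|D_a^u\psi\|^2+\|H_\eps^{1/2}\psi\|^2 .
\]
By \eqref{eq:coer2}, and by \eqref{eq:hardy} applied to $\sigma_u\psi$,
\begin{equation}\label{eq:coer3}
\sum_\alpha\|D_\alpha^u\psi\|+s^{-1}\|\psi\|+s^{-1}\|\ell\psi_x\|+\|\mathbf 1_{|x|\ge\theta s/2}\,\psi_x\|\lesssim E_u(\psi)^{1/2}.
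\end{equation}

\begin{proposition}[Energy estimate with varying mass operator]\label{prop:EE}
Let $|u|\le\eps$, and let $\psi$ be supported over $\Kc$ and solve $(\Tc_u+V)\psi=F$. Then
\[
E_u(\psi)(s)\lesssim E_u(\psi)(s_0)+\int_{s_0}^s\Big(\|F\|E_u(\psi)^{1/2}+\eps^{-3}\sup_\HH|\del_su|\,\|\psi\|^2\Big)ds' .
\]
\end{proposition}

\begin{proof}
Write $E=E_u(\psi)$ and $\tilde\psi=s\sigma_u\psi$. Then
\[
E=\int_{\HH\times\RR}\sum_i|D_i\tilde\psi|^2+V(x-u)\tilde\psi\cdot\tilde\psi ,
\]
and \eqref{eq:box} and \eqref{eq:T} give
\[
\big(\del_s^2-s^{-2}\Delta-\del_x^2+V(x-u)-k^{ij}D_iD_j\big)\tilde\psi=s\sigma_uF+F' .
\]
The term $F'$ comes from $c^jD_j$ and from commuting $k^{ij}D_iD_j$ with $s$. By \eqref{eq:block} and \eqref{eq:coer3}, its norm in $L^2(\HH\times\RR)$ is $O(s^{-3/2}E^{1/2})$.

Multiply by $2\del_s\tilde\psi$ and integrate. We obtain the derivative of
\[
\hat E=E+\int_{\HH\times\RR}\Big(-k^{00}|D_0\tilde\psi|^2+\sum_{i,j\ge1}k^{ij}D_i\tilde\psi\cdot D_j\tilde\psi\Big).
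\]
In this correction, and in the errors from integrating the terms with $k$ by parts, $D_3\tilde\psi$ occurs only where $|x|\ge\theta s$. So $\hat E$ is comparable to $E$, and these errors are $O(s^{-3/2}E)$. Differentiating $s^{-2}$ gives a term of favourable sign. Differentiating $V(x-u)$ gives a coefficient $O(\eps^{-3}|\del_su|)$. Gronwall's inequality concludes the proof, since $s^{-3/2}$ is integrable.
\end{proof}

\subsection{Estimates on a bounded time interval}

Let $\phi$ solve \eqref{eq:model} with data $(\phi_\app+\varphi_0,\del_t\phi_\app+\varphi_1)$ at $t=2$, where $\varphi_0,\varphi_1\in C_c^\infty$ are supported in $|y|\le1$. From now on $\delta>0$ is a number such that
\begin{equation}\label{eq:delta}
\|(\varphi_0,\varphi_1)\|_{H^{14}}\le\delta,\qquad
\|r_\app\|_{H^{14}([2,T]\times\RR^3)}\le\delta,\qquad
\|(r,r_x)\|_8\le\delta s^{-2},\qquad \delta\le\eps^K .
\end{equation}
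Constants will not depend on $\delta$.

\begin{lemma}\label{lem:local}
If $K$ is large in terms of $W,Q,h$, then $\phi$ exists on $[2,T]$, and
\[
\|\phi-\phi_\app\|_{H^{13}([2,T]\times\RR^3)}\preceq\delta .
\]
\end{lemma}

\begin{proof}
Let $\mathcal P=-\Box+\eps^{-2}W''(\phi_\app)$, and let $\psi$ be the retarded solution of $\mathcal P\psi=F$, with $F$ supported in $t\ge2$. We claim that there is $\varrho>0$, depending only on $h$ and $T$, such that
\begin{equation}\label{eq:step}
\|\psi\|_{L^2(t\le t_*+3\varrho)}\lesssim\|F\|_{L^2}
\end{equation}
whenever $F$ is supported in a ball of radius $\varrho$ centred at a time $t_*\in[2,T+1]$.

For $t\le t_*+3\varrho$, the support of $\psi$ lies in the concentric ball of radius $10\varrho$. Suppose first that this ball has distance at least $\varrho$ from $\Gamma$. The potential there is $\eps^{-2}W''(a_\pm)+O(1)$, and \eqref{eq:step} follows from the Klein-Gordon energy estimate.

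Otherwise use normal coordinates, with linear coordinates $(t',y')$ on the graph in which $\gamma$ is close to the Minkowski metric. By \eqref{eq:fermi}, in a fixed convex neighbourhood of the ball,
\[
\mathcal P=-\gamma_x^{\alpha\beta}\del_\alpha\del_\beta+H_\eps+O(1)\del_\alpha+O(\ell)\del_x+O(1).
\]
The part of $\operatorname{supp}\psi$ in question lies in a $t'$-interval of length $O(\varrho)$. By finite speed of propagation, $\psi$ vanishes near the boundary of the neighbourhood throughout this interval if $\varrho$ is small. Multiplication by $\del_{t'}\psi$ gives an energy comparable to
\[
\int|\del_{t',y'}\psi|^2+|\psi|^2+H_\eps\psi\cdot\psi\ dy'dx .
\]
By \eqref{eq:coer2} it controls all the lower order terms uniformly in $\eps$. This proves the claim.

By a partition of unity with bounded overlap, \eqref{eq:step} holds for all $F$ supported in $|t-t_*|\le\varrho/2$. The energy estimate for $\Box$ then bounds $\del\psi$ in the same region by $C\eps^{-2}\|F\|_{L^2}$. Multiply $\psi$ by a cutoff which rises from $0$ to $1$ on $[t_*+\varrho,t_*+2\varrho]$. The product is a retarded solution whose source lies in this later interval and has norm $O(\eps^{-2}\|F\|_{L^2})$. After $O(T/\varrho)$ repetitions, and a decomposition of a general $F$ in time, we obtain
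\[
\sup_{2\le t\le T'}\|(\psi,\del\psi)(t)\|_{L^2}\preceq\|F\|_{L^2([2,T']\times\RR^3)},\qquad T'\le T .
\]

Nonzero data are handled by subtracting $\psi(2)+(t-2)\del_t\psi(2)$. Commuting with spatial derivatives produces only lower order terms, with coefficients $\preceq1$. By induction,
\[
\sup_{2\le t\le T'}\|(\psi,\del\psi)(t)\|_{H^{12}}\preceq\|(\psi,\del_t\psi)(2)\|_{H^{14}}+\|\mathcal P\psi\|_{L^2([2,T'];H^{12})}.
\]
For $\psi=\phi-\phi_\app$ we have $\|\mathcal P\psi+r_\app\|_{H^{12}}\preceq\|\psi\|_{H^{12}}^2$ as long as $\|\psi\|_{H^{12}}\le1$. A continuity argument shows that the left side above is $\preceq\delta$ up to $T'=T$. Higher time derivatives are read off from the equation.
\end{proof}

\section{Bootstrap method}\label{sec:boot}

\subsection{The wave-Klein-Gordon system}

For $s\ge s_0$ we modulate as in \cite{Cuccagna}, writing
\begin{equation}\label{eq:decomp}
\phi\circ\Psi=\sigma_u\Phi,\qquad \Phi=A+v,\qquad \la v,q'\ra=0 .
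\end{equation}
Put $m_\eps=\la q',q'\ra\sim\eps^{-1}$. Since $\la A_x,q'\ra=m_\eps(1+O(\eps^2))$, the implicit function theorem provides this decomposition initially, and continues it as long as $v$ is small. Both $u$ and $v$ vanish for $p\notin\Kc$. Equation \eqref{eq:model} becomes
\[
\Fc(u,v):=\Tc_u\Phi+\eps^{-2}W'(\Phi)=0 .
\]
Separating the terms which are present for the planar wall, we get
\begin{equation}\label{eq:F}
\Fc=-\Box_0v+H_\eps v+(\Box_0u)q'+\Nc_1+\Nc_2+r+\Gc,
\end{equation}
where
\begin{align*}
\Nc_1&=\eps^{-2}\big(W'(q+v)-W'(q)-W''(q)v\big),\\
\Nc_2&=2\nabla u\cdot\nabla v_x+(\Box_0u)v_x-(\nabla u\cdot\nabla u)(q''+v_{xx}),\\
r+\Gc&=\sigma_u^{-1}(\Tc+\Box)\sigma_u\Phi-\sigma_u^{-1}\Box\sigma_u(A-q)+\eps^{-2}\big(W'(A+v)-W'(q+v)\big).
\end{align*}

The term $\Gc$ vanishes when $u=v=0$. In it, $u$ occurs without derivatives only through the argument $x+u$ of $k$ and $c$, and an $x$-derivative of these gains $s^{-1}$. So $\Gc$ is a finite sum of terms
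\begin{equation}\label{eq:G}
s^{-3/2}\,a(p,x,u,v)\,\mathbf m\,\xi
\end{equation}
of the following kind.
\begin{itemize}
\item The coefficient $a$ is bounded, with all derivatives in $Z,u,v$, for $|u|,|v|\le1$.
\item The factor $\mathbf m$ is a monomial in $u/s$, $Du$ and $D^2u$.
\item Either $\xi$ is a component of $(v,Dv,D^2v)$, or $\mathbf m\ne1$ and $\xi$ is a \emph{profile}. By this we mean a given function with $\sup_p\|Z^I\xi\|_{L^2_x}\preceq1$ for $|I|\le8$.
\end{itemize}

The derivative of $\Tc_u$ in the direction $\dot u$ is $[\dot u\del_x,\Tc_u]$. Hence
\begin{equation}\label{eq:lin}
\Fc'(u,v)[\dot u,\dot v]=\Lc(\dot v-\dot u\Phi_x)+\dot u\,\del_x\Fc(u,v),\qquad \Lc:=\Tc_u+\eps^{-2}W''(\Phi).
\end{equation}
Set $\Lc_0=\Tc+\eps^{-2}W''(A)$ and $w=v-uA_x$. By \eqref{eq:lin} at $u=v=0$,
\begin{equation}\label{eq:F2}
\Fc=r+\Lc_0w+ur_x+\Nc,\qquad \Nc=\Nc_1+\Nc_2+\Nc_3,
\end{equation}
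where $\Nc_3$ is $\Gc$ minus its linear part.

\subsection{Bootstrap assumption}

We use the norms
\begin{align*}
\mathbf E&=s^{-1}\|u\|_8+\|Du\|_8+\|(v,Dv)\|_8,\\
\mathbf X&=\mathbf E+\|v_{xx}\|_7+\|u\|_8+s\|Du\|_7+s\|\Box_0u\|_7,\\
\mathbf P&=\sup_{s_0\le s'\le s}s'\,\|(v,Dv)(s'\,\cdot)\|_{(L^2\cap L^\infty)(\HH;L^2_x)} .
\end{align*}
By Lemma~\ref{lem:local} and the implicit function theorem, the norm of $(u,v)$ in $H^{13}$ on $s_0\le s\le s_0+1$ is $\preceq\delta$. Thus $\mathbf X+\mathbf P\preceq\delta$ at $s=s_0+1$, and all the traces at $s=s_0$ used below are $\preceq\delta$.

Let $\mu=\eps^{-K_1}\delta$. We assume that the solution and the decomposition \eqref{eq:decomp} exist up to $s=s_1$, and that
\begin{equation}\label{eq:boot}
\mathbf X\le\mu s^{2/3},\qquad \mathbf P\le\mu\qquad\text{for }s_0+1\le s\le s_1 .
\end{equation}
The exponent $K_1$ is chosen large first, and $K$ is then chosen much larger. Consequently any quantity $\preceq\mu$ is at most $\eps$, any quantity $\preceq\mu^2$ is at most $\delta$, and any quantity $\preceq\mu^3$ is at most $\delta^2$.

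We denote by $\nn$ any nonnegative function of $s$ such that
\[
\Big(\int_{s-1}^s\nn^2\,ds'\Big)^{1/2}\lesssim\delta s^{2/3}\qquad\text{for }s_0+1\le s\le s_1 .
\]

\subsection{Direct estimates}

By \eqref{eq:sob} and \eqref{eq:boot},
\begin{equation}\label{eq:direct}
\begin{gathered}
|(v,Dv)|_\infty\lesssim\mu s^{-1},\qquad \|(D^2u,D^2v)\|_7\lesssim\mathbf X,\\
|Z^I(Du,\Box_0u)|_\infty\lesssim\mu s^{-4/3},\qquad |Z^I(u,v,Dv,D^2v)|_\infty\lesssim\mu s^{-1/3}\qquad(|I|\le5).
\end{gathered}
\end{equation}
In particular $|u|\le\eps$. In a product with several factors depending on $x$, all but one are of the form $Z^Jv$. We measure these in $H^1_x\subset L^\infty_x$.

\begin{lemma}\label{lem:N}
We have $\|\Nc\|_7\preceq\mu^2s^{-1/3}$, and for $|I|\le8$,
\[
\big\|Z^I\Nc-\Nc'(u,v)[Z^Iu,Z^Iv]\big\|_0\preceq\mu^2s^{-1/3}.
\]
\end{lemma}

\begin{proof}
Since $Zq=0$, both $Z^I\Nc_1$ and $\Nc_1'[Z^Iv]$ are sums of products of at least two factors $Z^Jv$, of total order $|I|$, with coefficients $O(\eps^{-2})$. By \eqref{eq:tame} with values in $H^1_x$, and the first bound in \eqref{eq:direct}, their norms are $\preceq\mu s^{-1}\mathbf X$.

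For $\Nc_2$ and $\Nc_3$, subtracting the linearisation removes the terms in which eight fields fall on a single unknown. Apart from $[Z^I,\Box_0]u$, what remains contains at most seven fields on each of
\[
u,\quad Du,\quad D^2u,\quad \Box_0u,\quad v,\quad Dv,\quad D^2v .
\]
The same is true of $Z^I\Nc_2$ and $Z^I\Nc_3$ for $|I|\le7$. We use \eqref{eq:prod} with $n=7$.

Every term from $\Nc_2$ has a factor $Du$ or $\Box_0u$, whose norm $\|\cdot\|_7$ is at most $s^{-1}\mathbf X$. These terms are therefore $\preceq s^{-2}\mathbf X^2\le\mu^2s^{-2/3}$. By \eqref{eq:comm}, so is $([Z^I,\Box_0]u)v_x$. The terms from $\Nc_3$ are at least quadratic and carry the factor $s^{-3/2}$ of \eqref{eq:G}, so they are $\preceq s^{-5/2}\mathbf X^2$.
\end{proof}

\section{Refined energy estimates}\label{sec:energy}

To avoid a loss of derivatives we use the good unknowns of Alinhac \cite{Alinhac},
\[
\psi_I=Z^Iw-(Z^Iu)v_x,\qquad |I|\le8 .
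\]
They satisfy $\|(\psi_I,\del_x\psi_I)\|_0\preceq\mathbf X$. Set
\[
\Ec=\sum_{|I|\le8}E_u(\psi_I)^{1/2},\qquad \Ec_0=\sum_{|I|\le8}E_0(Z^Iw)^{1/2},
\]
where $E_0$ is the energy with $u=0$. The differences between $\psi_I$ and $Z^Iw$, and between $D^u\psi_I$ and $D\psi_I$, are quadratic. So \eqref{eq:direct} gives
\begin{equation}\label{eq:EE0}
\Ec_0\le\Ec+\nn .
\end{equation}
The linear terms must be estimated with no loss in $\eps$. This is the purpose of the next lemma.

\begin{lemma}\label{lem:linear}
For $|J|\le7$ and $|I|\le8$,
\[
\|H_\eps Z^Jw\|\lesssim\Ec+\nn,\qquad \|[\Lc_0,Z^I]w\|\lesssim s^{-3/2}(\Ec+\nn).
\]
\end{lemma}

\begin{proof}
The fields $Z$ commute with $H_\eps$, and
\[
\Lc_0=H_\eps-\Box_0-k^{33}\del_x^2+\mathcal M,\qquad
\mathcal M=-\sum_{(i,j)\ne(3,3)}k^{ij}D_iD_j+c^jD_j+\eps^{-2}W''(A)-V .
\]
Each second order term of $\mathcal M$ contains some $D_\alpha$, which is a combination of the $Z$. By \eqref{eq:block}, a derivative $D_3$ in $\mathcal M$ has a coefficient which is $O(\ell s^{-3})$ for $|x|\le\theta s$. This structure is preserved under commutation with $Z$. Hence \eqref{eq:res} and \eqref{eq:coer3} give
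\[
\|Z^J\mathcal Mw\|+\|[\mathcal M,Z^I]w\|\lesssim s^{-3/2}\Ec_0 .
\]
Similarly $\|Z^J\Box_0w\|\lesssim\Ec_0$, and $\|[\Box_0,Z^I]w\|\lesssim s^{-2}\Ec_0$ by \eqref{eq:comm}.

By \eqref{eq:F2}, \eqref{eq:delta} and Lemma~\ref{lem:N}, we have $\|Z^J\Lc_0w\|\le\nn$. It follows that
\[
\|H_\eps Z^Jw\|\le\|Z^J(k^{33}w_{xx})\|+C\Ec_0+\nn .
\]
The coefficient $k^{33}$ is supported in $|x|\ge\theta s$, where \eqref{eq:coer2} applies with $n=2$. The term in which $k^{33}$ is not differentiated is absorbed on the left, by the choice of $s_0$. Induction on $|J|$ and \eqref{eq:EE0} give the first claim. It implies $\|[k^{33}\del_x^2,Z^I]w\|\lesssim s^{-3}(\Ec+\nn)$, which completes the proof of the second.
\end{proof}

\begin{proposition}[Refined energy estimates]\label{prop:energy}
We have $\mathbf E+\|v_{xx}\|_7\preceq\delta s^{2/3}$.
\end{proposition}

\begin{proof}
Put $\chi_I=Z^I(uA_x)-(Z^Iu)A_x$, so that $\psi_I=Z^Iv-(Z^Iu)\Phi_x-\chi_I$. Apply $Z^I$ to \eqref{eq:F2}, and compare with \eqref{eq:lin} for $(\dot u,\dot v)=(Z^Iu,Z^Iv)$. Since $\Fc(u,v)=0$, we find
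\[
\Lc\psi_I=[\Lc_0,Z^I]w-Z^Ir-[Z^I,r_x]u-\big(Z^I\Nc-\Nc'[Z^Iu,Z^Iv]\big)-(\Lc-\Lc_0)\chi_I .
\]
The first term is covered by Lemma~\ref{lem:linear}. The next three have norm at most $s^{-1}\nn$, by \eqref{eq:delta} and Lemma~\ref{lem:N}. For the last one, every term of $\chi_I$ has at most seven fields on $u$ and at least one on $A_x$, which gains $s^{-3}$. The coefficients of $\Lc-\Lc_0$ are $\preceq\mu$. So this term is also at most $s^{-1}\nn$.

By \eqref{eq:res} and the first bound in \eqref{eq:direct}, we have pointwise
\[
\Lc-(\Tc_u+V)=\eps^{-2}W''(\Phi)-V=O(s^{-3})+O(\eps^{-2}\mu s^{-1}).
\]
We use \eqref{eq:coer3} for the first part and $\|\psi_I\|_0\preceq\mathbf X$ for the second. This is where the bound on $u$ without a derivative $D$ is essential. Altogether,
\[
\|(\Tc_u+V)\psi_I\|\lesssim s^{-3/2}\Ec+s^{-1}\nn .
\]

Now apply Proposition~\ref{prop:EE}. Its last term is $\preceq\mu^3s^{4/3}$, hence at most $\delta^2s^{4/3}$. Also $\int_{s_0}^s\nn\,ds'/s'\lesssim\delta s^{2/3}$. Thus $\bar\Ec(s)=\sup_{[s_0,s]}\Ec$ satisfies
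\[
\bar\Ec(s)^2\lesssim\Ec(s_0)^2+\delta^2s^{4/3}+\delta s^{2/3}\bar\Ec(s)+\int_{s_0}^ss'^{-3/2}\bar\Ec^2\,ds' .
\]
The constant does not depend on $\eps$, so Gronwall's inequality gives $\Ec\preceq\delta s^{2/3}$.

It remains to separate $u$ from $v$. We have
\[
Z^Iw=Z^Iv-(Z^Iu)q'-Z^I\big(u(A-q)_x\big).
\]
The first two terms are orthogonal for $E_0$, because $\la v,q'\ra=0$ and $H_\eps q'=0$. By \eqref{eq:ansatz} and \eqref{eq:coer3},
\[
E_0\big(Z^I(u(A-q)_x)\big)\lesssim\eps^2\sum_{|J|\le8}E_0\big((Z^Ju)q'\big).
\]
So $\Ec_0$ controls the energies of $Z^Iv$ and of $(Z^Iu)q'$. The bound on $\mathbf E$ follows from \eqref{eq:EE0}, \eqref{eq:coer1} and \eqref{eq:coer3}. The same identity gives $\|H_\eps Z^Jv\|\preceq\|H_\eps Z^Jw\|+\Ec_0$. Lemma~\ref{lem:linear} and \eqref{eq:coer1} then bound $\|v_{xx}\|_7$.
\end{proof}

Interpolating by \eqref{eq:interp} between this proposition and $\mathbf P\le\mu$, we obtain
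\begin{equation}\label{eq:low}
\|(v,Dv)\|_3\preceq\mu^{5/8}\delta^{3/8}s^{1/4}.
\end{equation}

\section{Refined estimates for the wave component}\label{sec:wave}

\begin{lemma}[Momentum identity]\label{lem:momentum}
The displacement satisfies $\Box_0u=\dv J+F$, where
\[
\|J\|_8+s\|F\|_8\preceq\delta s^{-1/3},\qquad \|J\|_2+s\|F\|_2\preceq\delta s^{-3/4}.
\]
\end{lemma}

\begin{proof}
Let $\psi$ be either $\sigma_u\Phi$ or $A$. The quantity $\frac12|Q'|^2-W(Q)$ is constant, so $W(a_+)=W(a_-)$ and $\la W'(\psi),\psi_x\ra=0$. Integrating by parts in \eqref{eq:T} gives
\[
\la\Tc\psi+\eps^{-2}W'(\psi),\psi_x\ra=-\dv P[\psi]+R[\psi],
\]
where
\[
P^\alpha[\psi]=\int g^{\alpha j}D_j\psi\cdot\psi_x\,dx,\qquad
R[\psi]=\int\Big(b^jD_j\psi\cdot\psi_x-\tfrac12\del_xk^{ij}D_i\psi\cdot D_j\psi\Big)dx .
\]
Therefore
\[
\dv\big(P[\sigma_u\Phi]-P[A]\big)=R[\sigma_u\Phi]-R[A]+\la r,A_x\ra .
\]
Shift the integration variable by $u$ and use $\la\nabla v,q'\ra=0$. This gives
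\[
P[\sigma_u\Phi]-P[A]=-m_\eps\nabla u+J_0+J_1,\qquad
J_0=\la\nabla v,v_x\ra-\la2q'+v_x,v_x\ra\nabla u,
\]
where $J_1$ collects the terms containing $k$ or $A-q$. We take
\[
m_\eps J=J_0+J_1,\qquad m_\eps F=R[A]-R[\sigma_u\Phi]-\la r,A_x\ra .
\]

By \eqref{eq:tame} and \eqref{eq:direct}, $\|J_0\|_n\preceq\mu s^{-1}\|(Du,Dv)\|_n$. This is at most $\delta s^{-1/3}$ for $n=8$. By \eqref{eq:boot} and \eqref{eq:low}, it is at most $\delta s^{-3/4}$ for $n=2$.

As in \eqref{eq:G}, both $J_1$ and $s(R[\sigma_u\Phi]-R[A])$ are sums of terms $s^{-3/2}\int a\,\mathbf m\,\xi\,\xi'\,dx$. Here $\mathbf m$ is a monomial in $u/s$ and $Du$, each of $\xi,\xi'$ is a profile or a component of $Dv$, and at least one unknown occurs. By \eqref{eq:prod} and Proposition~\ref{prop:energy}, their norms $\|\cdot\|_8$ are $\preceq s^{-3/2}\mathbf E\preceq\delta s^{-5/6}$. Finally, $s\|\la r,A_x\ra\|_8\preceq\delta s^{-1}$.
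\end{proof}

\begin{proposition}[Refined estimates for $u$]\label{prop:u}
We have $\mathbf X\preceq\delta s^{2/3}$ and $|u|\preceq\delta t^{-1/2}$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:momentum} gives $s\|\Box_0u\|_7\preceq\delta s^{2/3}$. Apply Lemma~\ref{lem:wave} with $n=8$. Since $\int_{s_0}^s(1+\log(s/\lambda))\lambda^{-5/6}d\lambda\lesssim s^{1/6}$, we get
\[
[u]_8+s[\del_su]_7\preceq\nn .
\]
The terms of $\|u\|_8$ which contain a field $\del_s$ are bounded by $\mathbf E$. Thus $\|u\|_8\preceq\delta s^{2/3}$, and the same follows for $s\|D_au\|_7\lesssim\|u\|_8$. The remaining terms of $s\|D_0u\|_7$ contain $\del_s^2u$, and \eqref{eq:box} gives
\[
s\|\del_s^2u\|_6\lesssim s\|\Box_0u\|_6+\|Du\|_7\preceq\delta s^{2/3}.
\]
Together with Proposition~\ref{prop:energy}, this bounds $\mathbf X$.

For $n=2$ we use instead that $\lambda^{-5/4}\log\lambda$ is integrable. The term $s[J]_n$ in Lemma~\ref{lem:wave} arises only in the estimate of $\del_su$, so $[u]_2\preceq\delta s^{1/2}$. The pointwise bound follows from \eqref{eq:sob}.
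\end{proof}

\section{Refined estimates for the Klein-Gordon component}\label{sec:KG}

We now integrate along the rays $\omega=\mathrm{const}$. This method goes back to Klainerman \cite{Klainerman}; see also \cite{LM,DW}, and \cite{KS} for resonant systems of finitely many fields. Here the equation on each ray is a field equation in $(s,x)$, and we use only its energy.

\begin{proposition}[Refined pointwise estimates for $v$]\label{prop:v}
We have $\mathbf P\preceq\mu^{5/8}\delta^{3/8}$.
\end{proposition}

\begin{proof}
Let $\tilde v=sv$. By \eqref{eq:box} and \eqref{eq:F},
\begin{equation}\label{eq:ray}
\del_s^2\tilde v+H_\eps\tilde v+s\Nc_1=-s(\Box_0u)q'+sG,\qquad G=s^{-2}\Delta v-r-\Nc_2-\Gc .
\end{equation}
We first bound $\|G\|_2$, using \eqref{eq:direct}, \eqref{eq:low} and Proposition~\ref{prop:u}.
\begin{itemize}
\item The terms $s^{-2}\Delta v$ and $r$ are $\preceq\delta s^{-4/3}$.
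\item The total coefficient of $v_{xx}$ is $k^{33}-2k^{3\alpha}D_\alpha u+g^{\alpha\beta}D_\alpha uD_\beta u$, evaluated at $x+u$. With up to two fields $Z$ applied it is $O(s^{-8/3})$. This term is $\preceq\delta s^{-2}$.
\item The terms in which the function of $x$ is $q''$ or a profile contain a factor $u/s$, $Du$ or $D^2u$. They are $\preceq s^{-4/3}\cdot s^{-1}\mathbf X\preceq\delta s^{-5/3}$.
\item All other terms are a component of $v$, $Dv$ or $D_\alpha Dv$ times a coefficient $O(s^{-4/3})$. They are $\preceq s^{-4/3}\|(v,Dv)\|_3$.
\end{itemize}
Hence
\begin{equation}\label{eq:Gbound}
\|G\|_2\preceq\mu^{5/8}\delta^{3/8}s^{-13/12}.
\end{equation}

Let $U(x,v)$ be $\eps^{-2}W(q+v)$ minus its Taylor polynomial of degree two in $v$, so that $\del_vU=\Nc_1$. For each $\omega$ define
\[
e(s,\omega)=\tfrac12\la\del_s\tilde v,\del_s\tilde v\ra+\tfrac12\la H_\eps\tilde v,\tilde v\ra+s^2\int U(x,\tilde v/s)\,dx .
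\]
We have $\la\tilde v,q'\ra=0$, and pointwise $|U|+|v\cdot\del_vU|\lesssim\eps^{-2}|v|^3$ and $|v|\lesssim\mu/s$. By \eqref{eq:coer1}, $e^{1/2}$ is comparable to the norm of $(\del_s\tilde v,\tilde v_x,\eps^{-1}\tilde v)$ in $L^2_x$.

Pair \eqref{eq:ray} with $\del_s\tilde v$. The term with $q'$ drops out, and we obtain
\[
\del_se=\la sG,\del_s\tilde v\ra+s\int(2U-v\cdot\del_vU)\,dx\lesssim s\|G\|_{L^2_x}\,e^{1/2}+\mu s^{-2}e .
\]
Thus the critical term $\Nc_1$ leaves only an integrable error. By Gronwall's inequality,
\[
e^{1/2}(s,\omega)\lesssim e^{1/2}(s_0,\omega)+\int_{s_0}^ss'\|G(s'\omega)\|_{L^2_x}\,ds' .
\]
Take the norms in $L^2(\HH)$ and $L^\infty(\HH)$, and use \eqref{eq:sob} and \eqref{eq:Gbound}. This bounds the contributions of $v$, $v_x$ and $\del_sv=s^{-1}(\del_s\tilde v-v)$ to $\mathbf P$. The contribution of $D_av$ is $\lesssim s^{-1}\|v\|_3\preceq\delta$.
\end{proof}

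\section{Proof of the main results and further remarks}\label{sec:proof}

\paragraph{Closing the bootstrap.}
By Propositions~\ref{prop:u} and~\ref{prop:v}, there is $C$, depending only on $W,Q,h$, such that
\[
\mathbf X\le\eps^{K_1-C}\mu s^{2/3},\qquad \mathbf P\le\eps^{3K_1/8-C}\mu .
\]
For $K_1>3C$ and small $\eps$, this improves \eqref{eq:boot} by a factor $\frac12$.

The function $\phi\circ\Psi-A$ solves a semilinear wave equation with smooth coefficients. The slices $s=\mathrm{const}$ are spacelike for $g$, and on each of them the support is compact in $\omega$. The solution can therefore be continued in every Sobolev space as long as it is bounded, which \eqref{eq:direct} guarantees. The decomposition \eqref{eq:decomp} continues too, because $\la\Phi_x,q'\ra\ge m_\eps/2$. Hence \eqref{eq:boot} holds for all $s$.

By uniqueness, this solution, the solution of Lemma~\ref{lem:local}, and the planar wall $q$ for $p\notin\Kc$ together form a solution for all $t\ge2$. In $\Kc\cap\{s\ge s_0\}$ we have $s\ge t^{1/2}$ and, pointwise,
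\[
|\phi\circ\Psi-A|\lesssim\mu s^{-1}+\eps^{-1}|u| .
\]
We combine this with Proposition~\ref{prop:u} and Lemma~\ref{lem:local}, and increase $K$ if necessary. We conclude that there is $K\ge2$, depending only on $W,Q,h$, such that for every $M$ and all small $\eps$, the bounds \eqref{eq:delta} imply global existence and
\begin{equation}\label{eq:final}
\sup_{y,x}|\phi-\phi_\app|\le\eps^{-K/2}\delta\,t^{-1/2},\qquad t\ge2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $M=K+15$, and let $(\phi_0^\eps,\phi_1^\eps)$ be the data of $\phi_\app$ at $t=2$. By Proposition~\ref{prop:app}(ii) and (iii), the bounds \eqref{eq:delta} hold with $\delta=\eps^K$ for small $\eps$. Then \eqref{eq:main} follows from \eqref{eq:final} and Proposition~\ref{prop:app}(iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
For $h=0$ all the correctors vanish, so $\Psi=\mathrm{id}$, $\phi_\app=q$ and $r=r_\app=0$. Fix one sufficiently small $\eps\le1/R$. The rescaled function $\phi((t-2)/\eps,y/\eps,x/\eps)$ solves \eqref{eq:model} with this value of $\eps$. Its initial perturbation is supported in $|y|\le1$ and has norm at most $C_\eps\delta$. If $C_\eps\delta_0\le\eps^K$, then \eqref{eq:final} applies with $C_\eps\delta$ in place of $\delta$. Scaling back gives the theorem.
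\end{proof}

\paragraph{Concluding remarks.}
Theorem~\ref{thm:main} concerns membranes which remain smooth, and data which are prepared up to an error $\eps^K$. We have not tried to optimise $K$ or the number of derivatives. Two questions remain.
\begin{itemize}
\item Does \eqref{eq:main} hold for the data of the uncorrected profile $Q(\operatorname{dist}_\Gamma/\eps)$, where $\operatorname{dist}_\Gamma$ is the signed normal distance near $\Gamma$?
\item Is there an analogue when the kink belongs to a family with further moduli, so that $\ker H$ has dimension greater than one?
\end{itemize}

\end{document}
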